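\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\A{\mathbb A}
\def\B#1{\mathbf{#1}}
\def\D{\,\mathrm{d}}
\def\eps{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{voj}{Vojta's inequality}
\numberwithin{equation}{section}

\title[Additive inequalities and congruences]{The asymptotic formula for additive inhomogeneous inequalities and congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From Vojta's height inequality, a proof of which has recently been announced, we derive the asymptotic formula for additive inequalities in real polynomials of degree $k$, including Waring's problem with shifts, in $s\ge 2k+1$ variables. For congruences modulo a prime $p$ over intervals of length $p^\theta$, where $\theta>1/k$, we show that $2\lceil 1/\theta\rceil+1$ variables suffice.
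\end{abstract}
\maketitle

\section{Introduction}

Our subject is the diophantine inequality
\begin{align}\label{ineq}
 |\phi_1(x_1)+\dots+\phi_s(x_s)-\tau|<\eta,
\end{align}
where $\eta>0$ is fixed and the $\phi_i$ are real polynomials of degree $k\ge2$. We assume that among all their non-constant terms there are two whose coefficients are in irrational ratio. The model case is Waring's problem with shifts, in which $\phi_i(x)=(x-\theta_i)^k$ with $0<\theta_i<1$ and $\theta_1$ irrational.

Square root cancellation confines the Davenport--Heilbronn method to the range $s\ge 2k+1$, and for large $k$ the known results are far from this limit. Freeman \cite{Fr} proved the solubility of \eqref{ineq} in the indefinite case with about $4k\log k$ variables. Chow \cite{Ch1,Ch2} obtained the asymptotic formula for eleven shifted cubes, and for $2k^2-2k+3$ shifted $k$th powers when $k\ge4$. Biggs \cite{Bi} lowered the latter requirement to $s\ge k^2+(3k-1)/4$.

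The classical Waring problem has meanwhile advanced much further. Chow and Dietmann \cite{CD} proved a linear bound. Davidson and Wooley \cite{DW} brought the Bombieri--Lang conjecture to bear on Hypothesis $K^*$, following the announcement in \cite{OAI} of a proof of Vojta's conjecture (see also the account in \cite{HY}). These bounds concern exact equations between sums of powers, whereas the solutions of \eqref{ineq} lie on no prescribed variety over $\Q$. We show that the square root barrier can be reached for \eqref{ineq} all the same. The input that we take from \cite{OAI} is the following case of the Main Conjecture of \cite{Vo}.

\begin{voj}
Let $X$ be a smooth projective variety over $\Q$, let $D$ be a simple normal crossings divisor and $A$ an ample divisor on $X$, and let $\eps>0$. Then all $x\in X(\Q)$ outside a proper closed subset satisfy
\[
 m_\infty(D,x)+h_{K_X}(x)\le \eps h_A(x)+O(1).
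\]
Here $m_\infty(D,\cdot)$ is a local height for $D$ at the real place.
\end{voj}

Let $N(P;\tau)$ count the integer solutions of \eqref{ineq} with $1\le x_i\le P$. Denote the leading coefficient of $\phi_i$ by $\lambda_i$, and put
\[
 v(\beta)=\prod_{i=1}^s\int_0^1e(\beta\lambda_iz^k)\D z,\qquad
 \mathfrak J(t)=\int_\R v(\beta)e(-\beta t)\D\beta .
\]
One has $v(\beta)\ll(1+|\beta|)^{-s/k}$, so for $s>k$ the function $\mathfrak J$ is the continuous density of $\lambda_1z_1^k+\dots+\lambda_sz_s^k$ on the unit cube. Write
\[
 E(P;\tau)=N(P;\tau)-2\eta\,\mathfrak J(\tau P^{-k})P^{s-k}.
\]

\begin{thm}\label{main}
As $P\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] If $s\ge 2k+1$, then $E(P;\tau)=o(P^{s-k})$ uniformly in $\tau$.
\item[(b)] If $s\ge k+1$, then $\int_\R E(P;\tau)^2\D\tau=o(P^{2s-k})$.
\end{enumerate}
\end{thm}

In Waring's problem with shifts, part (a) shows that for $s\ge2k+1$ the number of solutions in positive integers is asymptotic to
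\[
 2\eta\,\Gamma(1+1/k)^s\,\Gamma(s/k)^{-1}\tau^{s/k-1}\qquad(\tau\to\infty).
\]
Thus seven shifted cubes suffice. By part (b), sums of $k+1$ shifted powers come within $\eta$ of all $\tau\in[0,Y]$ outside a set of measure $o(Y)$. Here $k+1$ is best possible when $\eta$ is small, since sums of $k$ shifted powers take only $O(Y)$ values up to $Y$.

For congruences the same method gives a number of variables that does not grow with the degree. Vinogradov's mean value theorem, applied directly, calls for about $k^2$.

\begin{thm}\label{cong}
Let $k\ge2$, $1\le m\le k$, $s\ge2m+1$ and $\kappa>0$. There is a $\delta>0$ with the following property. Let $p$ be a prime with $P\le p\le\min\{P^m,P^{k-\kappa}\}$, and let $\psi_1,\dots,\psi_s\in\mathbb F_p[x]$ have degree $k$. Then for every $n$ the congruence
\[
 \psi_1(x_1)+\dots+\psi_s(x_s)\equiv n\pmod p\qquad(1\le x_i\le P)
\]
has $(1+O(P^{-\delta}))P^s/p$ solutions. The implied constant depends only on $k$, $s$ and $\kappa$.
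\end{thm}

Both theorems rest on Vojta's inequality. The preprint \cite{OAI} is very recent and its proof is not checked here, so a reader who does not wish to rely on it should regard them as conditional. One expects part (a) of Theorem \ref{main} to persist for smaller $s$, but our method does not pass the square root barrier.

The main step, Proposition \ref{tangent}, bounds the number of integer points of a variety in a box by the number of integer tangent vectors in that box, uniformly in the coefficients. We prove it by joining many copies of the system along a fixed number of parameters, so that a crude estimate at the link becomes negligible. This is the principle of the fibre powers of Caporaso, Harris and Mazur \cite{CHM}, and of the complification arguments of Br\"udern and Wooley \cite{BW} and Brandes \cite{Br}. Heights are read as determinants of tangent lattices in Peyre's work \cite{Pe}, and Pasten \cite{Pa} relates the $abc$ conjecture to small arithmetic derivatives. The reduction of a mean value to the critical points of the phase has a function field counterpart in the work of Sawin \cite{Sa} and Hase-Liu \cite{HL}. The use of auxiliary curves goes back to Bombieri and Pila \cite{BP}.

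As usual, $e(z)=e^{2\pi iz}$, and $\|z\|$ is the distance from $z$ to the nearest integer. The letter $P$ denotes a large integer. Estimates containing $\eps$ are asserted for every $\eps>0$, with implied constants depending on $\eps$, and the value of $\eps$ may change between occurrences.

\section{Heights and tangent lattices}

Given $\B B=(B_1,\dots,B_n)$ with all $B_i\ge1$, we equip $\R^n$ with the norm $(\sum_i v_i^2/B_i^2)^{1/2}$, and write $\det_{\B B}\Lambda$ for the determinant of a lattice $\Lambda\subseteq\Z^n$ in this norm. Suppose that $\Lambda$ has rank $w$, and let $\Delta_I$ run over the $w\times w$ minors of a basis. Then
\begin{align}\label{CB}
 ({\det}_{\B B}\Lambda)^2=\sum_{|I|=w}\Delta_I^2\prod_{i\in I}B_i^{-2}.
\end{align}
The zero lattice has determinant $1$.

\begin{lem}\label{strata}
Let $V\subseteq\A^n$ be Zariski closed and defined over $\Q$. There is a finite collection of irreducible subvarieties of $V$ such that every $\B z\in V\cap\Z^n$ is a smooth point of a member $W$ for which
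\[
 {\det}_{\B B}(T_{\B z}W\cap\Z^n)\ll_V H\qquad\text{whenever }\max\{1,|z_i|\}\le B_i\le H\quad(1\le i\le n).
\]
\end{lem}

\begin{proof}
By noetherian induction it is enough to prove the bound for the integer points of an irreducible variety $W$ outside a proper closed subset. We may suppose that $w=\dim W\ge1$ and that $W(\Q)$ is Zariski dense. Let $\overline W$ be the closure of $W$ in $(\mathbb P^1)^n$. Choose a projective resolution $\pi:X\to\overline W$ for which $D=\pi^{-1}(\overline W\setminus W)$ is a simple normal crossings divisor. We consider only smooth points $\B z=\pi(x)$ over which $\pi$ is an isomorphism.

For $|I|=w$ put $\omega_I=\bigwedge_{i\in I}\mathrm dz_i$. The minors $\Delta_I$ of $T_{\B z}W\cap\Z^n$ are coprime integers, and $\omega_I(x)=\Delta_I\omega$ for some non-zero rational element $\omega$ of the fibre of $K_X$ at $x$. Fix an adelic metric on $K_X$ that comes from a smooth model at almost all primes. Fix also a metric on $\mathcal O(D)$ at the real place, and let $|\cdot|_{\log}$ be the resulting metric on $K_X+D$. Up to a bounded error,
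\[
 m_\infty(D,x)+h_{K_X}(x)=-\log|\omega|_{\log}-\sum_p\log|\omega|_p .
\]
Since $\pi^{-1}$ is a rational map, we have $h_A(x)\ll\log 2H$ outside a proper closed subset. Vojta's inequality therefore gives
\begin{align}\label{voj}
 |\omega|_{\log}\prod_p|\omega|_p\gg H^{-1}
\end{align}
outside such a subset.

By coprimality, $|\omega|_p=\max_I|\omega_I(x)|_p$. The forms $\omega_I$ are regular on $\pi^{-1}(W)$, and $x$ lies in the compact preimage of $\Z_p^n$ in $X(\Q_p)$. Hence $|\omega|_p$ is bounded for each $p$. It is at most $1$ at every prime at which $\pi$ extends to the smooth model. Thus $\prod_p|\omega|_p\ll1$.

Near any point of $X(\mathbb C)$, either $z_i$ is holomorphic, or $1/z_i$ is a unit times a monomial in local equations for the components of $D$. So either $\mathrm dz_i$ or $\mathrm dz_i/z_i$ is a local section of $\Omega^1_X(\log D)$. By compactness,
\[
 |\Delta_I|\,|\omega|_{\log}=|\omega_I(x)|_{\log}\ll\prod_{i\in I}\max\{1,|z_i|\}.
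\]
With \eqref{voj} this yields $\Delta_I\ll H\prod_{i\in I}B_i$, and \eqref{CB} completes the proof.
\end{proof}

\section{Complification}

Fix a finite system $\Phi$ of polynomials with integer coefficients in the variables $\B a=(a_1,\dots,a_r)$ and $\B z=(z_1,\dots,z_n)$. Let $H\ge2$, let $\B a$ be an integer vector with $|a_i|\le H$, and suppose that $1\le B_i\le H$. Put
\[
 \mathcal Z=\{\B z\in\Z^n:\ \Phi(\B a,\B z)=0,\ |z_i|\le B_i\},
\]
and for $\B z\in\mathcal Z$ define
\[
 \Lambda(\B z)=\Big\{\B v\in\Z^n:\ \sum_iv_i\frac{\partial\Phi}{\partial z_i}(\B a,\B z)=0\Big\},\qquad
 \rho(\B z)=\#\{\B v\in\Lambda(\B z):\ |v_i|\le B_i\}.
\]
Implied constants in this section may depend on $\Phi$, but not on $\B a$, $\B B$ or $H$.

\begin{prop}\label{tangent}
For $K\ge1$, the number of $\B z\in\mathcal Z$ with $\rho(\B z)\le K$ is $O(KH^\eps)$.
\end{prop}

We begin by linking $L$ copies of the system.

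\begin{lem}\label{link}
For all positive integers $L$ and $w$ there is a closed set $E_{L,w}\subseteq\A^{r+nL}$ of dimension less than $w$, depending only on $\Phi$, $L$ and $w$, with the following property. If $\B z_1,\dots,\B z_L\in\mathcal Z$ and $(\B a,\B z_1,\dots,\B z_L)\notin E_{L,w}$, then the orthogonal sum $\Lambda(\B z_1)\oplus\dots\oplus\Lambda(\B z_L)$ has a sublattice of rank at least $w-r$ and determinant $O_L(H^{r+1})$.
\end{lem}

\begin{proof}
Apply Lemma \ref{strata} to the set defined by $\Phi(\B a,\B z_j)=0$ $(1\le j\le L)$, with weights $H$ for the coordinates of $\B a$ and $\B B$ for each $\B z_j$. Let $E_{L,w}$ be the union of the resulting subvarieties of dimension less than $w$. At a point outside it we obtain a tangent lattice $\Lambda$ of rank at least $w$ and determinant $O_L(H)$.

The kernel $\Lambda_0$ of the projection of $\Lambda$ to the first $r$ coordinates has rank at least $w-r$, and it lies in $\bigoplus_j\Lambda(\B z_j)$. By \eqref{CB}, the image has determinant at least $H^{-r}$. The projection does not increase lengths, so $\det\Lambda\ge H^{-r}\det\Lambda_0$.
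\end{proof}

\begin{proof}[Proof of Proposition \ref{tangent}]
We may suppose that $H$ is large. Fix $\gamma>0$, and call $\B z\in\mathcal Z$ \emph{rigid} if $\Lambda(\B z)$ contains no non-zero vector with $|v_i|\le H^\gamma B_i$ for all $i$. We claim that the number $R$ of rigid points is $O_\gamma(1)$.

Choose $L>r$ with $(r+1)/(L-r)<\gamma$. A fixed variety of dimension $j$ has $O(R^j)$ points in any product of sets of at most $R$ numbers, as one sees by slicing and B\'ezout's theorem. Hence only $O(R^{L-1})$ of the $R^L$ tuples of rigid points give points of $E_{L,L}$. For any other tuple, Lemma \ref{link} and Minkowski's theorem supply a non-zero vector in $\bigoplus_j\Lambda(\B z_j)$ of length $O(H^{(r+1)/(L-r)})$. A non-zero component of this vector contradicts rigidity. Thus $R^L\ll R^{L-1}$, which proves the claim.

Now let $\mathcal S$ be the set of points with $\rho(\B z)\le K$. We may take $K\le(3H)^n$ and $\eps\le1$. For $\B z\in\mathcal S$, call $\B v\in\Lambda(\B z)$ \emph{short} if $|v_i|\le H^\eps B_i$ for all $i$. On dividing this region into boxes with sides at most $B_i$, we see that there are at most $K_1=(3H^\eps)^nK$ short vectors. Choose a prime $q$ with $2K_1<q\le4K_1$. No non-zero short vector $\B v$ is divisible by $q$, for otherwise the $q$ vectors $j\B v/q$ $(1\le j\le q)$ would all be short.

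Averaging over $\B c\in\{0,\dots,q-1\}^n$, we find a $\B c$ such that, for at least half of the points of $\mathcal S$, no non-zero short vector satisfies $q\mid\B c\cdot\B v$. At least $|\mathcal S|/(2q)$ of these points have $\B c\cdot\B z\equiv b\pmod q$ for the same $b$ with $0\le b<q$.

Adjoin to $\Phi$ the equation $\B c\cdot\B z=b+qu$, with new parameters $\B c,b,q$ and a new unknown $u$. All of these are bounded by $H^C$ for some $C=C(n)$. The selected points are rigid for the enlarged system, with $H^C$ in place of $H$ and $\gamma=\eps/C$. The claim gives $|\mathcal S|\ll q\ll KH^{n\eps}$.
\end{proof}

Lemma \ref{link} also provides an auxiliary curve.

\begin{lem}\label{aux}
Let $d\ge1$ and $0<\gamma<1$. There is an $\ell=\ell(d,\gamma)$ such that the following holds when $P$ is large in terms of $d$ and $\gamma$. If $\psi$ is a polynomial of degree at most $d$ with coefficients in $[0,1)$, then the points $(x,y)\in\Z^2$ with
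\[
 1\le x\le P^{1-\gamma},\qquad|\psi(x)-y|\le1/P
\]
lie on a curve of degree at most $\ell$ defined over $\Q$.
\end{lem}

\begin{proof}
Put $H=Q=P^{d+2}$, and obtain $\Psi\in\Z[x]$ by rounding down the coefficients of $Q\psi$. Our points give solutions $\B z=(x,y,t)$ of $\Psi(x)-Qy=t$ in the box $\B B=(P^{1-\gamma},H,2Q/P)$. The parameters are $Q$ and the coefficients of $\Psi$, so $r=d+2$. The lattice $\Lambda(\B z)$ has the basis $(1,0,\Psi'(x))$, $(0,1,-Q)$, whose members have length $O(H^2)$. The minor belonging to $x$ and $t$ in \eqref{CB} shows that $\det_{\B B}\Lambda(\B z)\ge P^\gamma/2$.

Fix $L$ with $\gamma L>(d+2)(3r+1)$. Since $\dim E_{L,2L}<2L$, some non-zero polynomial $G\in\Q[x_1,y_1,\dots,x_L,y_L]$ vanishes on $E_{L,2L}$. Let $\ell$ be a positive integer with $\ell\ge\deg G$. If our points lie on no curve of degree at most $\ell$, then we can choose $L$ of them in turn so that $G\ne0$. Lemma \ref{link} then gives a sublattice of $\bigoplus_j\Lambda(\B z_j)$ of rank at least $2L-r$. Completing it to full rank with at most $r$ of the basis vectors, we obtain $(P^\gamma/2)^L\ll H^{3r+1}$. This is false for large $P$.
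\end{proof}

\section{Points near polynomial curves and the mean value estimate}

We first show that only polynomial curves carry many integer points.

\begin{lem}\label{curves}
Let $C$ be a plane curve over $\Q$ of degree at most $\ell$. The points of $C\cap\Z^2$ in $[-H,H]^2$ are covered by $O_\ell(H^\eps)$ sets of the form $\{(X(u),Y(u)):u\in\Z\}$, where $X$ and $Y$ are integer-valued polynomials of degree at most $\ell$, possibly constant.
\end{lem}

\begin{proof}
We may suppose that $C$ is absolutely irreducible and has more than $\ell^2$ of these points. They then determine its equation, whose coefficients may therefore be taken of size $H^{O(1)}$. We discard the $O(1)$ singular points.

The auxiliary functions, equations and identities below can be chosen with degree $O(1)$ and with coefficients of height $H^{O(1)}$. Indeed, consider the space of plane curves of the given degree and genus with a marked smooth point. Each construction can be made over the residue field of any point of this space. It then spreads out over an open subset of the closure of that point, and noetherian induction applies.

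\emph{Genus at least two.} Vojta's inequality with $D=0$ implies that rational points are not dense on varieties of general type over $\Q$. By \cite[Theorem 1.1]{CHM}, this bounds the number of rational points on a curve of genus at least two in terms of the genus. So there are $O(1)$ points.

\emph{Genus one.} Let $g_1=x$, $g_2=y$, $g_3,\dots,g_n$ generate the coordinate ring of the normalisation $\widetilde C$ of $C$. Scale $g_3,\dots,g_n$ to be integral over $\Z[x,y]$, so that $\mathcal O=\Z[g_1,\dots,g_n]$ takes integer values at our points. Let $\xi$ be the derivation dual to a non-zero regular differential on the projective model, scaled so that $\xi\mathcal O\subseteq\mathcal O$. As $\xi$ has no zeros, the ideal generated in $\mathcal O$ by the $\xi g_i$ contains a positive integer $\Delta\le H^{O(1)}$.

Fix $\gamma>0$ and an integer $J>1/\gamma$. For each of our points $\B z$ we define functions $x_0=x,x_1,\dots,x_J$ as follows. Let $\mu_j$ be the least positive rational number such that
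\[
 \mu_j\,(\xi g)(\B z)\in\Z\quad\text{for all }g\in\{g_1,\dots,g_n,x_1,\dots,x_j\},
\]
and put $x_{j+1}=\mu_j\xi x_j$. Then $x_{j+1}(\B z)\in\Z$ and $\mu_j\Delta\in\Z$. By induction $x_j\in\Delta^{-j}\mathcal O$, so $\Delta^j$ is an integer multiple of $\mu_j$. Hence $\mu_j\Delta$ divides $\Delta^{j+1}$.

Our points therefore fall into $O(H^\eps)$ classes, in each of which the $\mu_j$ and the dyadic sizes of the $x_j(\B z)$ are constant. Within a class, $x_j$ is a fixed non-zero multiple of $\xi^jx$. This is not the zero function, because $\xi$ raises the order of each pole by one. We discard the $O(1)$ points at which some $x_j$ vanishes. Every remaining point has $|x_0(\B z)|\le H$ and $|x_J(\B z)|\ge1$, so for some $j<J$ it satisfies
\begin{align}\label{slow}
 |x_{j+1}(\B z)|>H^{-\gamma}|x_j(\B z)|.
\end{align}

Fix a class and an index $j$. Embed $\widetilde C$ by $(g_1,\dots,g_n,x_1,\dots,x_j)$, and regard the coefficients of generators of its ideal as parameters. The tangent lattice at $\B z$ is generated by the vector with entries $\mu_j(\xi g)(\B z)$. Choose a box containing the class in which the weight of the coordinate $x_j$ is at most $2|x_j(\B z)|$. Then \eqref{slow} implies $\rho(\B z)\le5H^\gamma$, and Proposition \ref{tangent} leaves $O(H^{\gamma+\eps})$ such points. As $\gamma$ is arbitrary, $C$ has $O(H^\eps)$ points in all.

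\emph{Genus zero.} There is a birational parametrisation
\[
 x=G_1(a,b)/G_0(a,b),\qquad y=G_2(a,b)/G_0(a,b)
\]
by integral binary forms of degree $\deg C$ with no factor common to all three. Each of our points arises from coprime integers $a,b$ of size $H^{O(1)}$. At such a pair the greatest common divisor of the three forms divides a fixed positive integer $\Delta\le H^{O(1)}$. Hence $G_0(a,b)\mid\Delta$.

Suppose that $G_0$ has two non-proportional linear factors over its splitting field. After scaling, their values at $(a,b)$ are algebraic integers that divide a fixed non-zero integer, and this integer and all their conjugates have size $H^{O(1)}$. The divisor bound for ideals and the count of units of bounded height are uniform in fields of bounded degree. They leave $O(H^\eps)$ possibilities for the two values, and these determine $(a,b)$.

Otherwise a unimodular substitution makes $G_0$ a multiple of a power of $b$, so $b\mid\Delta$. For each of the $O(H^\eps)$ values of $b$ that occur, $x$ and $y$ are polynomials in $a$ with coefficients in $\Delta^{-1}\Z$. For a prime $p\mid\Delta$, the set of $a\in\Z_p$ at which a polynomial of degree at most $\ell$ is integral is a union of at most $\ell$ residue classes modulo powers of $p$. To see this, group the $a$ according to the nearest root. Hence the $a\in\Z$ that make both $x$ and $y$ integral form at most $\prod_{p\mid\Delta}\ell^2\ll H^\eps$ arithmetic progressions. Each progression gives a pair $X,Y$ of the required kind.
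\end{proof}

\begin{lem}\label{small}
Let $d\ge1$ and $0<\gamma<1$, and let $P$ be large in terms of $d$ and $\gamma$. Let $\psi(x)=\theta x^d+\cdots$ be a real polynomial of degree at most $d$. Suppose that $K\ge1$ and that $\|\psi(x)\|\le1/P$ for at least $KP^{3\gamma}$ integers $x\in[1,P]$. Then there is an integer $c$ with
\[
 1\le c<P/K\qquad\text{and}\qquad\|\theta c^d\|\le P^{-1}K^{-d}.
\]
\end{lem}

\begin{proof}
After translating $x$ by an integer and reducing the coefficients modulo $1$, we may suppose that $\gg KP^{2\gamma}$ of these integers lie in $[1,P^{1-\gamma}]$ and that Lemma \ref{aux} applies. By Lemma \ref{curves} there are integer-valued polynomials $X,Y$ of degree at most $\ell$, and $U\gg KP^\gamma$ integers $u$ with distinct values $X(u)$, such that
\[
 |X(u)|\le P\qquad\text{and}\qquad|\psi(X(u))-Y(u)|\le1/P.
\]

If a polynomial of degree at most $j$ is bounded by $M$ at these $U$ integers, then its coefficient of $u^j$ is $O_j(MU^{-j})$. This follows by interpolating at $j+1$ of them with mutual distances $\gg U$. Let $j=\deg X\ge1$, and write the leading coefficient of $X$ as $\pm c/\ell!$ with $c$ a positive integer. Then $c\ll P/U$.

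The coefficients of $Y$ lie in $\Z/\ell!$. We must have $\deg Y\le dj$, since otherwise the leading coefficient of $\psi(X)-Y$ would be too large. The coefficient of $u^{dj}$ in $\psi(X)-Y$, multiplied by $\ell!^d$, now shows that $\|\theta c^d\|\ll P^{-1}U^{-d}$. The factor $P^\gamma$ in the lower bound for $U$ absorbs the implied constants.
\end{proof}

We can now prove the mean value estimate behind both theorems.

\begin{thm}\label{mean}
Let $k\ge2$ and $1\le m\le k$, and let $q$ be a prime with $P\le q\le2P^k$. Let $\phi$ be a real polynomial of degree $k$ with leading coefficient $a/q$, where $a\in\Z$ and $q\nmid a$. Then the number $I_m$ of solutions of
\[
 \Big\|\sum_{i=1}^m\big(\phi(x_i)-\phi(y_i)\big)\Big\|\le\frac1q\qquad(1\le x_i,y_i\le P)
\]
satisfies $I_m\ll P^\eps(P^m+P^{2m}/q)$. The implied constant depends only on $k$ and $\eps$.
\end{thm}

The case $\phi(x)=x^k/q$ with $m=k$ and $q\ge P^k$ is Hypothesis $K^*$, for which we refer to \cite{DW}. What matters here is that $q$ may be smaller and that the lower coefficients are arbitrary real numbers.

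\begin{proof}
Put $Q=qP^k$. Reduce the coefficients of $\phi$ modulo $1$ and round them down to multiples of $1/Q$. This gives a polynomial $\phi_0=\Psi/Q$ with $\Psi\in\Z[x]$. It has the same leading coefficient modulo $1$, and $\|\phi(x)-\phi_0(x)\|\le1/q$ for integers $x\in[1,P]$. For $0\le b<q$ let $R(b)$ count the integer solutions $(\B x,y,t)$ of
\begin{align}\label{cell}
 \Psi(x_1)+\dots+\Psi(x_m)=Qy+bP^k+t\qquad(1\le x_i\le P,\ 0\le t<P^k).
\end{align}
By Cauchy's inequality, $I_m\ll\sum_bR(b)^2$.

Apply Proposition \ref{tangent} to \eqref{cell} with $H=P^{3k}$, taking the weights $P$, $H$ and $P^k$ for the $x_i$, $y$ and $t$. The parameters are $Q$, $bP^k$ and the coefficients of $\Psi$. A tangent vector in this box is determined by its first $m$ coordinates, so $\rho$ is at most
\[
 \rho^*(\B x)=\#\Big\{\B v\in\Z^m:\ |v_i|\le P,\ \Big\|\sum_{i=1}^m\phi_0'(x_i)v_i\Big\|\le1/q\Big\}.
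\]
Let $R_K(b)$ be the contribution to $R(b)$ from the $\B x$ with $K\le\rho^*(\B x)<2K$, where $K$ runs over powers of $2$. The proposition gives $R_K(b)\ll KP^\eps$, whence
\begin{align}\label{lin}
 I_m\ll(\log P)\sum_K\sum_bR_K(b)^2\ll P^\eps\sum_{\B x}\rho^*(\B x).
\end{align}

Majorising both conditions in the definition of $\rho^*$ by Fej\'er weights, we find that
\begin{align}\label{fejer}
 \sum_{\B x}\rho^*(\B x)&\ll\frac1q\sum_{|h|<q/2}\Big(\sum_{x=1}^P\min\big\{P,\,P^{-1}\|h\phi_0'(x)\|^{-2}\big\}\Big)^m\notag\\
 &\ll\frac{P^m}q\sum_{|h|<q/2}M(h)^m,
\end{align}
where
\[
 M(h)=\max_{\beta\in\R}\#\{1\le x\le P:\ \|h\phi_0'(x)-\beta\|\le1/P\}.
\]

Fix a small $\gamma>0$. If $h\ne0$ and $M(h)\ge KP^{3\gamma}$ with $K\ge1$, then Lemma \ref{small} with $d=k-1$ gives a positive integer $c<P/K$ such that
\[
 \|hkac^{k-1}/q\|\le P^{-1}K^{1-k}.
\]
Since $q\nmid kac$, each $c$ accounts for at most $2qP^{-1}K^{1-k}$ non-zero values of $h$ with $|h|<q/2$. So there are at most $2qK^{-k}$ such $h$ in all. As $m\le k$ and $M(0)=P$, a dyadic dissection gives
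\[
 \sum_{|h|<q/2}M(h)^m\ll P^m+qP^{3m\gamma}\log P.
\]
Since $\gamma$ is arbitrary, the theorem follows from \eqref{lin} and \eqref{fejer}.
\end{proof}

\section{The Davenport--Heilbronn method}

The remaining steps follow the method of Bentkus and G\"otze \cite{BG} and Freeman \cite{Fr}. We need a standard description of large Weyl sums.

\begin{lem}\label{weyl}
There is a $\sigma=\sigma(k)>0$ such that, if $\delta\ge P^{-\sigma}$ and
\[
 \Big|\sum_{x=1}^Pe(\alpha_1x+\dots+\alpha_kx^k)\Big|\ge\delta P,
\]
then some positive integer $q$ satisfies $q+\sum_jP^j\|q\alpha_j\|\ll\delta^{-k-\eps}$.
\end{lem}

\begin{proof}
For small $\sigma$, the simultaneous form of Weyl's inequality \cite[Theorem 5.1]{Ba} gives integers $q\ge1$ and $a_j$, which we may take without a common factor, such that $Z=q+\sum_jP^j|q\alpha_j-a_j|$ is at most $P^{1/2}$. By \cite[Theorems 7.1--7.3]{Va} the sum is then $O(q^\eps PZ^{-1/k}+Z)$. The second term is negligible in comparison with $\delta P$, so $Z\ll\delta^{-k-\eps}$.
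\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
 f_i(\alpha)=\sum_{x=1}^Pe(\alpha\phi_i(x)),\qquad F=f_1\cdots f_s,\qquad V(\alpha)=P^sv(P^k\alpha).
\]
Fix $T\ge\max_i|\lambda_i|^{-1}$, and allow implied constants to depend on $T$ and the $\phi_i$. Choose a prime $q\in[P^k,2P^k]$. A Fej\'er majorant and Theorem \ref{mean}, applied to $\phi_i/(\lambda_iq)$, give
\[
 \int_{-T}^T|f_i|^{2k}\D\alpha\ll\#\Big\{\B x,\B y:\ \Big|\sum_{j=1}^k\big(\phi_i(x_j)-\phi_i(y_j)\big)\Big|\le|\lambda_i|\Big\}\ll P^{k+\eps}.
\]
For $\delta\ge P^{-\sigma}$, the condition on the leading coefficient in Lemma \ref{weyl} shows that $|f_i(\alpha)|\ge\delta P$ only on a subset of $[-T,T]$ of measure $O(\delta^{-2k-\eps}P^{-k})$. We sum over dyadic $\delta$, and use the preceding bound where $|f_i|<P^{1-\sigma}$. This yields
\begin{align}\label{free}
 \int_{-T}^T|f_i(\alpha)|^t\D\alpha\ll_t P^{t-k}\qquad(t>2k).
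\end{align}

Next fix $\delta>0$, and suppose that $|\alpha|\le T$ and $|F(\alpha)|\ge\delta P^s$. By Lemma \ref{weyl} there is a positive integer $q_0\ll_\delta1$ such that $\|q_0\alpha a\|\ll_\delta P^{-j}$ whenever $a$ is the coefficient of $x^j$ in some $\phi_i$ and $j\ge1$. Take two such coefficients $a,a'$ in irrational ratio, and let $b,b'$ be the integers nearest to $q_0\alpha a$ and $q_0\alpha a'$. These integers are bounded, and $ba'-b'a\ll_\delta1/P$. For large $P$ this forces $b=b'=0$, so $\alpha\ll_\delta1/P$. The condition on $\lambda_1$ then gives $|\alpha|\le AP^{-k}$ for some $A$ independent of $P$. We may take $A\ge1/\delta$.

Let $u=1$ in case (a) and $u=2$ in case (b), and choose $u'$ with $2k/s<u'<u$. By H\"older's inequality and \eqref{free},
\[
 \int_{AP^{-k}<|\alpha|\le T}|F|^u\D\alpha\le(\delta P^s)^{u-u'}\int_{-T}^T|F|^{u'}\D\alpha\ll\delta^{u-u'}P^{us-k}.
\]
The integral of $|V|^u$ over $|\alpha|>AP^{-k}$ is $O(A^{1-us/k}P^{us-k})$. For $|\alpha|\le AP^{-k}$, a comparison of sums with integrals gives $F(\alpha)=V(\alpha)+O_A(P^{s-1})$.

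Let $w_-\le\mathbf 1_{(-\eta,\eta)}\le w_+$ be Selberg's functions \cite[Chapter 1]{Mo}. Their Fourier transforms are continuous and supported in $[-T,T]$, and $\widehat w_\pm(0)=2\eta\pm1/T$. Since $\delta$ is arbitrary, the last three estimates give
\begin{align}\label{Lu}
 \int_\R|F(\alpha)\widehat w_\pm(\alpha)-V(\alpha)\widehat w_\pm(0)|^u\D\alpha=o(P^{us-k}).
\end{align}
The Fourier transform of $F\widehat w_\pm-V\widehat w_\pm(0)$ is
\[
 E_\pm(\tau)=\sum_{\B x}w_\pm\Big(\sum_i\phi_i(x_i)-\tau\Big)-(2\eta\pm1/T)\,\mathfrak J(\tau P^{-k})P^{s-k}.
\]
In case (a), \eqref{Lu} gives $\sup_\tau|E_\pm(\tau)|=o(P^{s-k})$. In case (b), it gives $\int|E_\pm|^2=o(P^{2s-k})$ by Plancherel's theorem. Finally,
\[
 |E(P;\tau)|\le|E_+(\tau)|+|E_-(\tau)|+T^{-1}\mathfrak J(\tau P^{-k})P^{s-k}.
\]
The function $\mathfrak J$ is bounded and has compact support, so both assertions follow on letting first $P$ and then $T$ tend to infinity.
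\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}]
Put $S_i(h)=\sum_{x=1}^Pe(h\psi_i(x)/p)$, and let $\delta$ be small in terms of $k$ and $\kappa$. Suppose that $p\nmid h$ and $|S_i(h)|\ge P^{1-2\delta}$, and let $a$ be the leading coefficient of $\psi_i$. Lemma \ref{weyl} gives a positive integer $q<P\le p$ with $\|qha/p\|<P^{\kappa-k}\le1/p$, which is impossible. Hence $|S_i(h)|<P^{1-2\delta}$ whenever $p\nmid h$.

Since $p\le P^m$, Theorem \ref{mean} gives
\[
 \frac1p\sum_{h=1}^p|S_i(h)|^{2m}\ll P^{2m+\eps}/p.
\]
By orthogonality and H\"older's inequality, the number of solutions differs from $P^s/p$ by at most
\[
 \frac1p\sum_{h=1}^{p-1}\prod_{i=1}^s|S_i(h)|\ll P^{(1-2\delta)(s-2m)}P^{2m+\eps}/p\ll P^{s-\delta}/p.\qedhere
\]
\end{proof}

\end{document}
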